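# Uncomputability of the Capacity of MIMO Dual-Hop Relay Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the capacity of multiple-input multiple-output (MIMO) dual-hop systems in which a multi-antenna source reaches a multi-antenna destination through single-antenna relays. The noise is Gaussian, and the channel coefficients are fixed, rational and known to every node. We first show that any code, however nonlinear, behaves like an amplify-and-forward (AF) scheme when the relays are individually weak and the destination is given a little side information. We then construct systems whose capacity records whether a given Turing machine halts, using the theorem MIP\* = RE. It follows that no algorithm can approximate the capacity to within a certain fixed percentage. Nor can any algorithm achieve an additive error bounded by a computable sublinear function of the number of antennas, so the linear order of the known approximation gap is the best possible. The results also hold for the best AF rate and for four-hop networks of single-antenna nodes. In particular, Gaussian relay networks have no computable single-letter capacity formula, and no effective family of converse bounds is tight for all of them.

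## I. Introduction

Multiple antennas raise the rate of a wireless link, and relays extend its range. The MIMO dual-hop system is the simplest architecture that combines the two, and it is often operated with the AF protocol. Zhong, Ratnarajah, Jin and Wong [1] determined the outage probability, error rate and ergodic capacity of the best single-stream beamformer for a fixed-gain relay, and left multi-stream transmission to later work. Behind such analyses lies the question of how much any scheme can achieve. For relay networks this question goes back to [2], and for parallel Gaussian relays to [3].

Most general answers are asymptotic or approximate. Scaling laws for many relays were found in [4], [5]. The capacity of the symmetric single-antenna parallel network was determined to within a constant in [6]. For arbitrary Gaussian networks, the cut-set bound exceeds the capacity by at most a constant times the total number of antennas [7], [8]. Courtade and Özgür [9] asked whether this gap could be made sublinear, and Wu and Özgür [10] showed that it cannot. Their result concerns the cut-set bound only. It leaves room for a better formula, and sharper converses continue to appear [11]. Even the best rate with linear relays is generally known only as a supremum over all block lengths [12].

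Undecidability results are known for other communication problems. These include network coding with several messages [13], [14], channels with memory [15], [16], and multiple-access channels with entangled senders [17]. None of them applies to one classical message sent over a memoryless Gaussian relay network.

In this paper we therefore keep the two-hop topology of [1], let each relay antenna process its own observations arbitrarily, and ask whether the capacity can be computed.

Our main result, Theorem 4, is that it cannot be computed even approximately. No algorithm achieves a certain fixed relative error, and none achieves a computable additive error sublinear in the number of antennas. To our knowledge, this is the first uncomputability result for the capacity of a single-source, single-destination Gaussian relay network. The proof has three parts:

1. A linearization theorem, valid for all codes and block lengths, replaces weak relays by matrices.
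2. A channel construction makes a target rate attainable only if certain nearly unitary matrices satisfy prescribed linear relations.
3. A reduction shows that the existence of such matrices is undecidable, with a constant gap.

The third part rests on the theorem MIP\* = RE of Ji, Natarajan, Vidick, Wright and Yuen [18], which is the only deep result we import. No quantum resource appears in the communication model. Noncommuting matrices arise because relays can mix their received symbols over time.

Several tools are adapted from earlier work. Conditioning on a noisy copy of the input is the basic step of stochastic localization [19]. Enforcing linear constraints through a norm maximization is in the spirit of [20]. The encoding of a projection by two unitaries appears in [21]. The Fourier analysis in Appendix C follows Håstad's long-code test [22].

Section II describes the system. Section III establishes the three parts above. Section IV applies them to the capacity, to converse bounds, to AF relaying and to single-antenna networks. Section V concludes, and the longer proofs are in the appendices.

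*Notation.* Logarithms are natural, $\jmath=\sqrt{-1}$, and $\|\cdot\|$ is the Euclidean or Frobenius norm. For a $d\times d$ complex matrix $A$ we write
$$\tau(A)=\operatorname{tr}(A)/d,\qquad \|A\|_2^2=\tau(A^\dagger A),\qquad |A|=(A^\dagger A)^{1/2}.$$
The $\|\cdot\|_2$-distance from $A$ to the unitary group is $\||A|-I\|_2$. A real-linear map on $\mathbb C^N$ is identified with a real $2N\times2N$ matrix, whose Frobenius norm is written $\|\cdot\|_{\mathbb R}$. A complex number is called rational if its real and imaginary parts are rational.

## II. System Model

The source has $n_s$ antennas, the destination has $n_d$, and there are $n_r$ single-antenna relays. The *size* of the system is $\nu=n_s+n_r+n_d$. Relay $k$ has a channel vector $h_k\in\mathbb C^{n_s}$ from the source and a channel vector $g_k\in\mathbb C^{n_d}$ to the destination. There is no direct link. The system is *rational* if all these vectors have rational entries.

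A code of length $N$ uses $N$ slots on each hop. The source maps a uniform message, possibly at random, to $X=(x_1,\dots,x_{n_s})$ with $x_r\in\mathbb C^N$. Write $h^\dagger X=\sum_r\bar h_rx_r$. Relay $k$ receives $y_k$ and applies an arbitrary measurable map $f_k:\mathbb C^N\to\mathbb C^N$. The destination receives $Y$, where
$$y_k=h_k^\dagger X+z_k,\qquad Y=\sum_{k=1}^{n_r}g_k\otimes f_k(y_k)+Z. \tag{1}$$
The noise entries are i.i.d. $\mathcal{CN}(0,1)$ and independent of the source. The power constraints are
$${\tt E}\|X\|^2\le n_sN,\qquad {\tt E}\|f_k(y_k)\|^2\le N. \tag{2}$$
The capacity $C$ is the supremum of the rates achievable with vanishing average error probability. Rates are in nats per pair of slots, so the half-duplex factor $1/2$ is omitted.

In an AF scheme of block length $d$, relay $k$ multiplies each block of $d$ received symbols by a matrix $F_k$. The best rate of such a scheme is
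$$C_{\sf AF}^{(d)}=\max\ \frac1d\log\det\big(I+K^{-1}G_F\Gamma G_F^\dagger\big), \tag{3}$$
where
$$G_F=\sum_kg_kh_k^\dagger\otimes F_k,\qquad K=I+\sum_kg_kg_k^\dagger\otimes F_kF_k^\dagger.$$
The maximum is over the $F_k$ and the input covariance $\Gamma$, subject to (2) with $N=d$. We put $C_{\sf AF}=\sup_dC_{\sf AF}^{(d)}$, so that $C_{\sf AF}\le C$. The scheme of [1] has $d=1$, equal relay gains and $\Gamma$ of rank one.

## III. Properties of the End-to-End Channel

### A. Linear Representation of an Arbitrary Code

Give the destination the side information
$$V=\sqrt\delta\,X+W,$$
where $W$ is fresh i.i.d. $\mathcal{CN}(0,1)$ noise. For small $\delta$ this reveals little about the message. It nevertheless linearizes every relay whose observation is much weaker than $V$.

**Theorem 1.** *Suppose that $\|h_k\|^2\le\delta/4$ for all $k$. For every code there are a vector $b(V)$ and real-linear maps $A_k=A_k(V)$ on $\mathbb C^N$ such that*
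$$Y=b(V)+BX+e+Z,\qquad BX=\sum_kg_k\otimes A_k(h_k^\dagger X). \tag{4}$$
*The noise $Z$ is independent of $(X,V,e)$. Moreover, ${\tt E}\|A_k\|_{\mathbb R}^2\le2N$ and ${\tt E}\|e\|^2\le\beta^2N$, where*
$$\beta=\Big(\sum_k\|g_k\|^2\Big)^{1/2}+\frac1\delta\sum_k\|g_k\|\,\|h_k\|^2 .$$

*Proof:* See Appendix A. ∎

The error level $\beta$ depends neither on the code nor on its length. This gives the following converse.

**Corollary 1.** *Regard $X$ as a real vector and let $\Sigma=2\,{\tt E}\{XX^T\mid V\}$. Then ${\tt E}\operatorname{tr}\Sigma\le2n_sN$, and for every $\theta>0$,*
$$\frac{I(X;Y)}N\le\frac1{2N}{\tt E}\log\det(I+B\Sigma B^T)+n_s\delta+n_d\theta+\Big(1+\frac1\theta\Big)\beta^2. \tag{5}$$

*Proof:* The trace bound follows from (2). We have $I(X;Y)\le I(X;V)+h(Y|V)-h(Z)$ and $I(X;V)\le n_sN\delta$. By the Gaussian entropy bound,
$$h(Y|V)-h(Z)\le\tfrac12{\tt E}\log\det\big(I+2{\tt E}\{(BX+e)(BX+e)^T\mid V\}\big).$$
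Now use
$$(p+e)(p+e)^T\preceq(1+\theta)pp^T+(1+1/\theta)ee^T$$
with $p=BX$. The term in $e$ is removed by the inequality $\log\det(P+Q)\le\log\det P+\operatorname{tr}Q$, valid for $P\succeq I$ and $Q\succeq0$. Removing the factor $1+\theta$ costs at most $n_dN\theta$. ∎

### B. Systems Built from a Subspace

Let $\mathcal S\subseteq\mathbb C^n$ be a subspace with orthogonal projector $\Pi$. We call $\mathcal S$ *admissible* if $\Pi$ has rational entries and $\Pi_{rr}\le1/4$ for all $r$. The matrix solutions of the linear relations defining $\mathcal S$ form the space
$$\mathcal S_d=\Big\{(L_1,\dots,L_n):\ L_r\in\mathbb C^{d\times d},\ \ \sum_l\Pi_{rl}L_l=L_r\ \text{ for all } r\Big\}.$$
Their distance from unitarity is measured by
$$D(\mathcal S)=\inf_{d\ge1}\ \inf_{L\in\mathcal S_d}\ \frac1n\sum_{r=1}^n\big\||L_r|-I\big\|_2^2. \tag{6}$$

For an integer $m\ge4n$, define a rational system $\mathcal N(\mathcal S,m)$ with $n_s=n_d=n$ as follows. For each $l\in\{1,\dots,n\}$ and each $\sigma\in\{\pm1,\pm\jmath\}^n$, it contains $m^3$ relays of *type* $(l,\sigma)$, with
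$$h_k=\frac\sigma m,\qquad g_k=\frac3{m^24^n}\operatorname{diag}(\sigma)\,\pi_l. \tag{7}$$
Here $\pi_l$ is the $l$th column of $\Pi$.

### C. Capacity Bounds

The next theorem relates the capacity of this system to (6).

**Theorem 2.** *Let $\mathcal S$ be admissible. The capacity of $\mathcal N(\mathcal S,m)$ satisfies*
$$C\le n\Big(\log10-\frac{D(\mathcal S)}8\Big)+\frac{20n^4}{\sqrt m}. \tag{8}$$
*If $\mathcal S_d$ contains a tuple of unitary matrices, then*
$$C_{\sf AF}^{(d)}\ge n\Big(\log10-\frac2m\Big). \tag{9}$$

*Proof:* See Appendix B. ∎

### D. Subspaces That Encode the Halting Problem

It remains to show that the two cases in Theorem 2 cannot be told apart.

**Theorem 3.** *There are an absolute rational constant $c_0\in(0,1]$ and an algorithm that maps each Turing machine $\mathcal M$ to an admissible subspace $\mathcal S$ with the following properties.*

1. *If $\mathcal M$ halts, then some $\mathcal S_d$ contains a tuple of unitary matrices.*
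2. *If $\mathcal M$ does not halt, then $D(\mathcal S)\ge c_0$.*

*Proof:* See Appendix C. ∎

## IV. Capacity Analysis

Throughout this section $\gamma=c_0/32$.

### A. Approximation of the Capacity

Theorems 2 and 3 combine as follows.

**Proposition 1.** *From a Turing machine $\mathcal M$ one can compute integers $n,\nu_0$ and, for each $J\ge1$, a rational system of size $J\nu_0$ with $n_s=n_d=Jn$, such that*
$$\begin{aligned}
C\ge C_{\sf AF}&\ge n_s(\log10-\gamma)&&\text{if $\mathcal M$ halts},\\
C_{\sf AF}\le C&\le n_s(\log10-3\gamma)&&\text{otherwise}.
\end{aligned} \tag{10}$$

*Proof:* Take $\mathcal S$ from Theorem 3 and an integer $m\ge(20n^3/\gamma)^2$. Theorem 2 gives (10) for $J=1$.

For general $J$, take $J$ copies of $\mathcal N(\mathcal S,m)$, with one source controlling all transmit antennas and one destination observing all receive antennas. Using the copies separately gives the lower bound. Conversely, a code of length $N$ for $J$ copies is a code of length $JN$ for one copy, and it satisfies (2). Hence the capacity of $J$ copies is at most $J$ times that of one copy. ∎

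We can now state the main result.

**Theorem 4.** *Neither of the following algorithms exists.*

1. *An algorithm that, given any rational dual-hop system, returns a rational number $\hat C$ with $|\hat C-C|\le\gamma C/4$.*
2. *An algorithm that, given any rational dual-hop system, returns a rational number $\hat C$ with $|\hat C-C|\le\varphi(\nu)$, where $\varphi:\mathbb N\to\mathbb Q$ is any fixed computable function with $\varphi(\nu)/\nu\to0$.*

*Both statements remain true with $C_{\sf AF}$ in place of $C$.*

*Proof:* Given $\mathcal M$, apply the supposed algorithm to a system from Proposition 1. For the first statement take $J=1$. For the second, search for $J$ with $\varphi(J\nu_0)\le\gamma Jn/2$. The search terminates because $\varphi$ is sublinear.

Since $(\log10)/4<0.6$, in both cases (10) gives
$$\hat C/n_s\ge\log10-1.6\gamma\quad\text{if $\mathcal M$ halts},\qquad \hat C/n_s\le\log10-2.4\gamma\quad\text{otherwise}.$$
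This decides the halting problem, which is impossible. The same argument applies to $C_{\sf AF}$. ∎

The cut-set approximations of [7], [8] are computable and have error $O(\nu)$. By Theorem 4, no computable formula improves this to $O(\nu/\log\nu)$, or even to $O(\nu/\log\log\nu)$.

The theorem also rules out single-letter characterizations of the usual kind. These optimize computable continuous functions over explicitly given compact sets, such as covariance matrices or distributions on alphabets of computably bounded size. Their values can be computed by a finite grid search to any accuracy.

### B. Converse Bounds

One might still hope for an infinite hierarchy of upper bounds that converges to the capacity at an unknown speed. This is also impossible.

**Corollary 2.** *No algorithm, given any rational system, lists rational upper bounds on $C$ whose infimum is $C$. Moreover, consider any recursively axiomatized theory that proves only true statements of the form "$C<r$", with rational $r$ and a specified rational system. Some true statement of this form is not provable in the theory.*

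*Proof:* Given $\mathcal M$, take the system of Proposition 1 with $J=1$. Compute a rational $r$ strictly between the two thresholds in (10). Then $C<r$ if and only if $\mathcal M$ does not halt.

Run $\mathcal M$ in parallel with a search for a listed bound below $r$, or for a proof of $C<r$. If the search succeeded whenever $C<r$, exactly one of the two processes would stop. This would decide the halting problem. ∎

### C. Block Length of AF Relaying

For fixed $d$, the determinant in (3) is a rational function on a compact semialgebraic set. Hence $C_{\sf AF}^{(d)}$ is computable by quantifier elimination, and the difficulty lies entirely in the supremum over $d$.

**Corollary 3.** *There is no computable function $d_0$ of the rational system such that $\max_{d\le d_0}C_{\sf AF}^{(d)}\ge C_{\sf AF}-1$ always holds.*

*Proof:* Such a function would let us approximate $C_{\sf AF}$ to within 2 nats, contrary to Theorem 4. ∎

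Thus the memory that AF relays need in order to come within one nat of their best rate has no computable bound, although the channel itself is memoryless.

### D. Networks of Single-Antenna Nodes

The multi-antenna terminals can be removed at the price of two more hops.

**Proposition 2.** *The statements about $C$ in Theorem 4 and Corollary 2 also hold for four-hop layered full-duplex Gaussian networks with rational gains, unit powers and one antenna per node. Here $\nu$ is the number of nodes.*

*Proof:* Take a system from Proposition 1 and regard each source antenna and each destination antenna as a separate node. Connect a new source to the first group, and the second group to a new destination. Give the new links an integer gain $\alpha$ with
$$\log(1+\alpha^2)>n_s\log(1+11m).$$

Any code for this network induces an input $X$ and relay maps satisfying (1) and (2). The new destination sees a degraded version of $Y$. The upper bound in (10) therefore persists.

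Suppose that $\mathcal M$ halts. Every node of the first group decodes the message and sends its component of the codeword used for (9). Every node of the second group observes a signal of variance at most 11. It compresses this signal with Gaussian test noise of variance $1/m$, at rate $\log(1+11m)$. The last hop carries all the indices by time division.

The noise covariance in the proof of (9) is now at most $(1+2/m)I$. With pipelining over blocks, every rate below $n_s(\log10-3/m)$ is achievable, and $3/m\le\gamma$. So the bounds on $C$ in (10) hold for a network of $J\nu_0+2$ nodes, and the earlier proofs apply. ∎

## V. Conclusion

We have shown that the capacity of MIMO dual-hop Gaussian relay systems is not computable, nor approximable to within a fixed percentage or a computable sublinear additive error. The same holds for the best AF rate. Exact formulas must therefore rely on special structure, such as the symmetry, restricted relay maps or fading averages used in earlier analyses. Our constructions need an unbounded number of relays. They do not decide whether the capacity of the three-node relay channel, or of networks of any fixed size, is computable.

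## Appendix A: Proof of Theorem 1

We begin with a lemma about a single relay.

**Lemma 1.** *Let $s$ be a random vector in $\mathbb R^{2N}$. Let $z,w\sim\mathcal N(0,\frac12I)$ be independent of $s$ and of each other. Let $0<\rho\le1/2$, and suppose that ${\tt E}\|f(s+z)\|^2\le N$. Put $\phi(s)={\tt E}_zf(s+z)$ and $v=s+\rho w$. Then there are a vector function $b$ and a matrix function $A$ such that*
$${\tt E}\|A(v)\|^2\le2N,\qquad {\tt E}\|\phi(s)-b(v)-A(v)s\|^2\le\rho^4N.$$

*Proof:* Define $\psi(v)={\tt E}_zf(v+\sqrt{1-\rho^2}\,z)$. The function $f$ is square integrable under some translate of the law of $z$. By the Cauchy–Schwarz inequality, $\psi$ is therefore finite and smooth everywhere. Set
$$A(v)=\nabla\psi(v),\qquad b(v)=\psi(v)-A(v)v+\frac{\rho^2}2\Delta\psi(v),$$
where $\nabla\psi$ is the Jacobian matrix. Neither function depends on the value of $s$.

Fix $s$ such that $f(s+z)$ is square integrable. Expand $f(s+z)=\sum_{j\ge0}f_j(z)$ into Hermite components of degree $j$, and put $a_j={\tt E}\|f_j(z)\|^2$. Then $f_0=\phi(s)$ and $\sum_ja_j={\tt E}_z\|f(s+z)\|^2$.

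Let $\mathcal L=w\cdot\nabla_w-\frac12\Delta_w$. We use the following standard identities [23, Sec. 2.7]:
$$\psi(s+\rho w)=\sum_j\rho^jf_j(w),\qquad \mathcal Lf_j=jf_j,\qquad {\tt E}\|\nabla f_j\|^2=2ja_j.$$
Components of different degrees are orthogonal, and so are their gradients. The factor $\rho^j$ justifies termwise differentiation in $L^2$. Hence
$${\tt E}_w\|A(v)\|^2=2\sum_{j\ge1}j\rho^{2j-2}a_j\le2\sum_ja_j. \tag{11}$$

Next apply $1-\mathcal L$ to $w\mapsto\psi(s+\rho w)$. Since $\rho w=v-s$, the result is $b(v)+A(v)s$. In the Hermite expansion the term of degree one cancels, so
$$b(v)+A(v)s=\phi(s)+\sum_{j\ge2}(1-j)\rho^jf_j(w).$$
For $j\ge2$ we have $(j-1)\rho^{j-2}\le1$. The last sum therefore has mean square at most $\rho^4\sum_ja_j$. Averaging this bound and (11) over $s$ proves the lemma. ∎

Apply the lemma to relay $k$ with
$$s_k=h_k^\dagger X,\qquad v_k=h_k^\dagger V/\sqrt\delta,\qquad \rho_k=\|h_k\|/\sqrt\delta.$$
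If $h_k=0$, simply take $A_k=0$ and $b_k=\phi_k(0)$. We obtain
$$\phi_k(s_k)=b_k(v_k)+A_k(v_k)s_k+r_k,\qquad {\tt E}\|r_k\|^2\le\rho_k^4N.$$
Thus (4) holds with $b(V)=\sum_kg_k\otimes b_k(v_k)$ and
$$e=\sum_kg_k\otimes\big(f_k(y_k)-\phi_k(s_k)\big)+\sum_kg_k\otimes r_k.$$

Given $X$, the terms of the first sum are independent and centered. Its mean square is therefore at most $N\sum_k\|g_k\|^2$. By the triangle inequality, the second sum has root mean square at most $\sqrt N\sum_k\|g_k\|\rho_k^2$. These estimates give the stated value of $\beta$. Finally, $e$ is a function of $X$, $W$ and the relay noises, all of which are independent of $Z$. ∎

## Appendix B: Proof of Theorem 2

Write ${\tt E}_\sigma$ for the uniform average over $\sigma$. From (7), $\sum_l\pi_l\pi_l^\dagger=\Pi$ and $\|\pi_l\|^2=\Pi_{ll}\le1/4$, we get
$$\sum_kg_kg_k^\dagger=\frac9{m4^n}\operatorname{diag}(\Pi_{11},\dots,\Pi_{nn})\preceq\frac Im,\qquad \sum_k\|g_k\|\|h_k\|^2\le\frac{3n^2}{2m}. \tag{12}$$

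### 1) Achievability

Let $(U_1,\dots,U_n)\in\mathcal S_d$ be unitary. Take $\Gamma=I$, and let every relay of type $(l,\sigma)$ use
$$F_k=(1+n/m^2)^{-1/2}U_l.$$
This meets the power constraints. Since ${\tt E}_\sigma\sigma_r\bar\sigma_s=\delta_{rs}$ and $\sum_l\Pi_{rl}U_l=U_r$, we have
$$G_F=3(1+n/m^2)^{-1/2}\operatorname{diag}(U_1,\dots,U_n).$$
By (12), $K\preceq(1+1/m)I$. The rate is therefore at least
$$n\log\Big(1+\frac9{(1+n/m^2)(1+1/m)}\Big)\ge n\Big(\log10-\frac2m\Big),$$
which proves (9).

### 2) Reduction of the converse to matrices

Apply Corollary 1 with $\delta=\theta=m^{-1/2}$. The hypothesis $\|h_k\|^2\le\delta/4$ holds because $m\ge4n$. By (12), $\beta\le3n^2/\sqrt m$. The last three terms of (5) thus total at most $20n^4/\sqrt m$.

Let $A_{l\sigma}$ be the average of $A_k$ over the relays of type $(l,\sigma)$. Then $B=3G$, where the $(r,s)$ block of $G$ is
$$G_{rs}=\sum_l{\tt E}_\sigma\big\{\sigma_r\Pi_{rl}\,A_{l\sigma}\,\bar\sigma_s\big\}. \tag{13}$$
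Scalars here denote multiplication operators on $\mathbb C^N$. They need not commute with $A_{l\sigma}$, which is only real-linear. Put
$$\|A\|_*^2=\sum_l{\tt E}_\sigma\|A_{l\sigma}\|_{\mathbb R}^2.$$
By convexity, ${\tt E}\|A\|_*^2\le2nN$.

For a real-linear map $M$ on $(\mathbb C^N)^n$, let $M_\parallel$ be its orthogonal projection onto
$$\{\operatorname{diag}(L_1,\dots,L_n):L\in\mathcal S_N\},$$
and let $M_\perp=M-M_\parallel$.

**Lemma 2.** *Every $G$ of the form (13) satisfies $\|G\|_{\mathbb R}^2+\|G_\perp\|_{\mathbb R}^2\le\|A\|_*^2$.*

*Proof:* Let $T$ be the map $A\mapsto G$. Write each block of a map $M$ as $M_{rs}=L_{rs}+K_{rs}$, with $L_{rs}$ complex-linear and $K_{rs}$ conjugate-linear. These two classes of maps are orthogonal. The adjoint of $T$ is
$$(T^*M)_{l\sigma}=\sum_{r,s}\Pi_{lr}\big(\bar\sigma_r\sigma_sL_{rs}+\bar\sigma_r\bar\sigma_sK_{rs}\big).$$

The characters $\bar\sigma_r\sigma_s$ with $r\ne s$ are distinct and nonconstant. Two characters $\bar\sigma_r\bar\sigma_s$ coincide only when their unordered index pairs coincide. Using orthogonality of characters and $\sum_l|\Pi_{lr}|^2=\Pi_{rr}$, we obtain
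$$\|T^*M\|_*^2\le\sum_l\Big\|\sum_r\Pi_{lr}L_{rr}\Big\|_{\mathbb R}^2+\sum_{r\ne s}\Pi_{rr}\|L_{rs}\|_{\mathbb R}^2+2\sum_{r,s}\Pi_{rr}\|K_{rs}\|_{\mathbb R}^2.$$
The first sum equals $\|M_\parallel\|_{\mathbb R}^2$. The other two total at most $\frac12\|M_\perp\|_{\mathbb R}^2$, because $\Pi_{rr}\le1/4$.

Now take $M=G_\parallel+2G_\perp$ and put $q=\|G_\parallel\|_{\mathbb R}^2+2\|G_\perp\|_{\mathbb R}^2$. Then $\|T^*M\|_*^2\le q$, and
$$q=\langle G,M\rangle=\langle A,T^*M\rangle\le\|A\|_*\sqrt q.$$
Hence $q\le\|A\|_*^2$, as claimed. ∎

### 3) A scalar inequality

The next lemma shows that a rate close to $n\log10$ forces the singular values of $G$ to be close to one.

**Lemma 3.** *For all $u,v\ge0$,*
$$\log(1+9u^2v^2)\le\log10+0.9(u^2+v^2-2)-\tfrac14(u-1)^2.$$

*Proof:* Put $t=uv$ and
$$\Lambda(t)=\log10+1.8(t-1)-\log(1+9t^2).$$
Then
$$\Lambda'(t)=1.8\,\frac{(t-1)(9t-1)}{1+9t^2}.$$
We claim that $\Lambda(t)\ge\frac12(\sqrt t-1)^2$.

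On $[0,1/4]$ the minimum of $\Lambda$ is at an endpoint. Both $\Lambda(0)=\log10-1.8$ and $\Lambda(1/4)=\log6.4-1.35$ exceed $1/2$, so the claim holds there.

For $t\ge1/4$ we have
$$3.6(9t-1)(t+\sqrt t)\ge18t^2+18t^{3/2}\ge1+9t^2.$$
The derivative of $\Lambda(t)-\frac12(\sqrt t-1)^2$ therefore has the sign of $t-1$. This difference vanishes at $t=1$, which proves the claim.

Finally, $\sqrt t$ lies between $u$ and $v$, so $|u-1|\le|\sqrt t-1|+|u-v|$. Hence
$$\log10+0.9(u^2+v^2-2)-\log(1+9t^2)=\Lambda(t)+0.9(u-v)^2\ge\tfrac14(u-1)^2. \qquad ∎$$

### 4) Completion of the converse

Let $u_j$ and $v_j$, $1\le j\le2nN$, be the singular values of $G$ and $\Sigma^{1/2}$ in decreasing order. Horn's inequality for the singular values of a product [24, Thm. 3.3.14] gives
$$\log\det(I+9G\Sigma G^T)\le\sum_j\log(1+9u_j^2v_j^2).$$

Let $\operatorname{dist}(G)$ be the Frobenius distance from $G$ to the real orthogonal group, so that $\operatorname{dist}(G)^2=\sum_j(u_j-1)^2$. Apply Lemmas 2 and 3, together with ${\tt E}\|A\|_*^2\le2nN$ and ${\tt E}\operatorname{tr}\Sigma\le2nN$. This gives
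$$\begin{aligned}
{\tt E}\log\det(I+9G\Sigma G^T)
&\le2nN\log10-{\tt E}\big\{0.9\|G_\perp\|_{\mathbb R}^2+\tfrac14\operatorname{dist}(G)^2\big\}\\
&\le2nN\log10-\tfrac18{\tt E}\operatorname{dist}(G_\parallel)^2.
\end{aligned}$$
The last step uses $\operatorname{dist}(G_\parallel)\le\operatorname{dist}(G)+\|G_\perp\|_{\mathbb R}$.

For each value of $V$, we have $G_\parallel=\operatorname{diag}(L_1,\dots,L_n)$ with $L\in\mathcal S_N$. Each complex singular value occurs twice in the real representation, so
$$\operatorname{dist}(G_\parallel)^2=2N\sum_r\||L_r|-I\|_2^2\ge2nN\,D(\mathcal S).$$
Substituting in (5) and applying Fano's inequality proves (8). ∎

## Appendix C: Proof of Theorem 3

### 1) The external result

A *game* consists of finite sets $\mathcal Q$ and $\mathcal A$, a rational probability distribution $\mu$ on $\mathcal Q^2$, and winning sets $\mathcal W_{xy}\subseteq\mathcal A^2$. A *strategy* is a family of positive semidefinite $d\times d$ matrices $E_{xa}$ with $\sum_aE_{xa}=I$ for each $x$. Its value is
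$$\operatorname{val}(E)=\sum_{x,y}\mu(x,y)\sum_{(a,b)\in\mathcal W_{xy}}\tau(E_{xa}E_{yb}).$$

**Fact** (MIP\* = RE [18, Sec. 12]). *An algorithm maps each Turing machine $\mathcal M$ to a game with the following properties.*

- *If $\mathcal M$ halts, there is a strategy of value 1 consisting of orthogonal projections, in which $E_{xa}$ and $E_{yb}$ commute whenever $\mu(x,y)>0$.*
- *If $\mathcal M$ does not halt, every strategy, of any dimension, has value at most $1/2$.*

The first item is the value-1 "projective, consistent and commuting" strategy of [18]. Consistency makes its state a trace on the finite-dimensional algebra generated by the measurements, and we restrict to a matrix summand of positive weight. The second item is the bound of [18] on the entangled value, applied to the measurements $E$ and $E^T$ on a maximally entangled state.

Below we keep only the pairs $(x,y)$ with $\mu(x,y)>0$ and the questions occurring in them.

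### 2) Construction of the subspace

Introduce variables $P_0$, $P_{xa}$ and $P_{xy,w}$, for $w=(w_1,w_2)\in\mathcal W_{xy}$. Impose the linear relations
$$\sum_aP_{xa}=P_0,\qquad \sum_{w:\,w_1=a}P_{xy,w}=P_{xa},\qquad \sum_{w:\,w_2=b}P_{xy,w}=P_{yb}. \tag{14}$$

A *test* is a tuple $t=(x,y,f,g,h)$. The pair $(x,y)$ is drawn from $\mu$. The functions $f:\mathcal W_{xy}\to\{\pm1\}$ and $g,h:\mathcal A\to\{\pm1\}$ are then drawn uniformly and independently. The signs $(f(w),g(w_1),h(w_2))$ divide $\mathcal W_{xy}$ into eight cells, some of which may be empty. For a cell $i$, put $P_i=\sum_{w\in i}P_{xy,w}$. The test has $4^8$ associated linear forms,
$$\sum_{i=1}^8\omega_iP_i,\qquad \omega\in\{\pm1,\pm\jmath\}^8. \tag{15}$$

List all tests, with multiplicities proportional to their probabilities and divisible by four. Let $n$ be the resulting total number of forms. Define $\mathcal S\subseteq\mathbb C^n$ as the image of the solution space of (14) under these forms.

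Its projector is rational and computable. Every coordinate has at least four identical copies, so $|p_r|^2\le\|p\|^2/4$ for all $p\in\mathcal S$. Hence $\Pi_{rr}\le1/4$, and $\mathcal S$ is admissible. Working entry by entry, we see that $\mathcal S_d$ is obtained by substituting $d\times d$ matrix solutions of (14) in the same forms.

### 3) The halting case

Take the strategy from the first item of the Fact, and set
$$P_0=I,\qquad P_{xa}=E_{xa},\qquad P_{xy,(a,b)}=E_{xa}E_{yb}.$$
For a losing pair $(a,b)$ we have $\tau(E_{xa}E_{yb})=0$, and hence $E_{xa}E_{yb}=0$. So (14) holds. For each $(x,y)$, the $P_{xy,w}$ are mutually orthogonal projections summing to $I$. Every form (15) is therefore unitary.

### 4) The non-halting case

All distances below are in $\|\cdot\|_2$, and all constants implied by $O(\cdot)$ are absolute.

**Lemma 4.** *If $I-2P$ and $I-(1-\jmath)P$ are each within $2\eta$ of a unitary matrix, then $P$ is within $9\eta$ of an orthogonal projection.*

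*Proof:* Let $U$ be a unitary within $2\eta$ of $I-2P$. We have
$$I-(1-\jmath)P=\tfrac{1+\jmath}2I+\tfrac{1-\jmath}2(I-2P).$$
So $R=\frac{1+\jmath}2I+\frac{1-\jmath}2U$ is within $4\eta$ of a unitary. Since $R^\dagger R=I+\operatorname{Im}U$ and $|R|\preceq\sqrt2I$, it follows that
$$\|\operatorname{Im}U\|_2\le(1+\sqrt2)\,4\eta\le10\eta.$$
Move each eigenvalue of $U$ to the nearer of $\pm1$. This changes $U$ by at most $\sqrt2\|\operatorname{Im}U\|_2\le15\eta$, and it produces a matrix $I-2Q$ with $Q$ an orthogonal projection. Hence $\|P-Q\|_2\le17\eta/2$. ∎

Suppose that some $L\in\mathcal S_d$ satisfies
$$\frac1n\sum_r\||L_r|-I\|_2^2\le c\le1.$$
We construct a strategy of value $1-O(c^{1/4})$.

Choose a matrix solution of (14) that gives $L$. Let $\eta_t^2$ be the sum of the squared distances to the unitary group of the $4^8$ forms of test $t$. Then
$${\tt E}_t\,\eta_t^2\le4^8c. \tag{16}$$
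Multiplying all variables on the left by one unitary, we may assume that $P_0\succeq0$. Since $P_0$ is one of the forms of every test, $\|P_0-I\|_2\le\eta_t$ for all $t$.

*A product relation.* For each matrix $M$, fix a nearest Hermitian unitary matrix $\widetilde M$. Define
$$X_f=\sum_wf(w)P_{xy,w},\qquad Y^x_g=\sum_ag(a)P_{xa}.$$
The matrix $X_f$ also depends on $(x,y)$, whereas $Y^x_g$ depends only on $x$ and $g$.

Fix a test $t$ and write $\eta=\eta_t$. Let $P$ be any sum of its cell matrices $P_i$. Both $P_0-2P$ and $P_0-(1-\jmath)P$ occur in (15). By Lemma 4, $P$ is within $9\eta$ of a projection.

In particular, each $P_i$ is within $9\eta$ of a projection $Q_i$. The sum $S=\sum_iQ_i$ satisfies $\|S-I\|_2\le73\eta$, and therefore
$$\sum_{i\ne j}\|Q_iQ_j\|_2^2=\tau(S^2-S)\le8\|S-I\|_2=O(\eta). \tag{17}$$

Let $fgh$ denote the function $w\mapsto f(w)g(w_1)h(w_2)$. By (14), each of the four matrices
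$$X_{fgh},\qquad X_f,\qquad Y^x_g,\qquad Y^y_h$$
is a signed sum of the $P_i$. On each cell, the product of the four signs is 1.

Each of these matrices has the form $P_0-2P$, so it is within $19\eta$ of its Hermitian unitary approximation. That approximation is in turn within $O(\eta)$ of the corresponding signed sum of the $Q_i$, which has operator norm at most 8.

Expand the product of these four signed sums. The terms with four equal indices add up to $S$. Every other term contains a factor $Q_iQ_j$ with $i\ne j$, and is $O(\sqrt\eta)$ by (17). Thus
$$\operatorname{Re}\tau\big(\widetilde X_{fgh}\widetilde X_f\widetilde Y^x_g\widetilde Y^y_h\big)\ge1-O(\eta_t+\sqrt{\eta_t}). \tag{18}$$

*Fourier analysis.* For $\Omega\subseteq\mathcal W_{xy}$, put
$$\widehat X(\Omega)={\tt E}_f\Big\{\widetilde X_f\prod_{w\in\Omega}f(w)\Big\}.$$
Define $\widehat Y^x$ on subsets of $\mathcal A$ in the same way. These coefficients are Hermitian, and Parseval's identity gives
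$$\sum_\Omega\widehat X(\Omega)^2=I,\qquad \sum_\Omega\widehat Y^x(\Omega)^2=I. \tag{19}$$

Let $\Omega_1$ be the set of answers occurring an odd number of times as a first coordinate in $\Omega$. Define $\Omega_2$ likewise for the second coordinate. Expanding $\widetilde X_{fgh}$ and averaging gives
$${\tt E}_{f,g,h}\,\tau\big(\widetilde X_{fgh}\widetilde X_f\widetilde Y^x_g\widetilde Y^y_h\big)=\sum_\Omega\tau\big(\widehat X(\Omega)^2\,\widehat Y^x(\Omega_1)\,\widehat Y^y(\Omega_2)\big). \tag{20}$$

The unrounded matrix $X_f$ is linear in $f$, so its Fourier coefficients vanish unless $|\Omega|=1$. By (19), all the $\widehat Y$ are contractions. The terms of (20) with $|\Omega|\ne1$ therefore have total absolute value at most
$$\sum_{|\Omega|\ne1}\|\widehat X(\Omega)\|_2^2\le{\tt E}_f\|\widetilde X_f-X_f\|_2^2\le19^2\,{\tt E}_{f,g,h}\,\eta_t^2. \tag{21}$$

By (19), we also have $\sum_w\|\widehat X(\{w\})^2\|_2^2\le1$. The Cauchy–Schwarz inequality then bounds the total absolute value of the terms with $|\Omega|=1$ by
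$$\Big(\sum_{(a,b)\in\mathcal W_{xy}}\tau\big(\widehat Y^x(\{a\})^2\,\widehat Y^y(\{b\})^2\big)\Big)^{1/2}. \tag{22}$$

*The strategy.* Set $E_{xa}=\widehat Y^x(\{a\})^2$. By (19), the remainder $I-\sum_aE_{xa}$ is positive semidefinite. Add it to one arbitrary answer. This gives a strategy, and it can only increase the sum in (22).

Average (18) and (20)–(22) over $(x,y)$. Using (16) and Jensen's inequality, we obtain
$$\sqrt{\operatorname{val}(E)}\ge1-O(c^{1/4}).$$
Choose an absolute rational $c_0\in(0,1]$ so small that this implies $\operatorname{val}(E)>1/2$ when $c=c_0$. If $\mathcal M$ does not halt, no such strategy exists. Hence $D(\mathcal S)\ge c_0$. ∎
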